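\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Unidimensional simple theories are supersimple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{subclaim}[theorem]{Subclaim}
\newtheorem{example}[theorem]{Example}

\newcommand{\proof}{\noindent\textbf{Proof:} }
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\ind}{\downarrow}
\newcommand{\nind}{\not\downarrow}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}

\begin{document}
\maketitle

\begin{abstract}
We prove that every unidimensional simple theory is supersimple. The language may have any cardinality, and elimination of hyperimaginaries is not assumed. The proof rests on a dichotomy that holds in all simple theories: given a partial type $p_0$ of $SU$-rank 1, either some weakly minimal formula is almost $p_0$-internal, or every infinite definable set contains a non-algebraic type foreign to $p_0$. We also show that every unidimensional definable set in a simple theory has bounded finite $SU$-rank.
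\end{abstract}

\section{Introduction}

A simple theory is \emph{unidimensional} if no two non-algebraic types are orthogonal. Shelah asked whether a stable theory with this property must be superstable. Hrushovski showed that it must, first for countable languages by a Baire category argument [H0], and then in general by means of definable groups [H1].

For simple theories the corresponding conclusion, supersimplicity, has been obtained under additional hypotheses. Shami proved it for small theories [S4]. The other results assume that the theory is \emph{hypersimple}, that is, simple with elimination of hyperimaginaries. Pillay [P] treated countable hypersimple theories with the weak non finite cover property, and Shami [S1] treated all countable hypersimple theories. For an arbitrary language, Shami [S2] proved a dichotomy for partial types $p_0$ of $SU$-rank 1: either there is an unbounded open set, in a suitable topology, that is almost $p_0$-internal, or all $p_0$-internal types are s-essentially 1-based. He deduced supersimplicity for hypersimple unidimensional theories that are not s-essentially 1-based. In [S5] he obtained it for those that have a club of countable reducts coordinatized in finite rank. To our knowledge, both the uncountable hypersimple case and the countable simple case have remained open.

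In this paper we settle the problem in full: \emph{every unidimensional simple theory is supersimple} (Corollary \ref{main}). The main step is a new dichotomy, Theorem \ref{dichotomy}. It makes no assertion about 1-basedness. Instead, it shows that the first alternative of [S2, Theorem 2.3] holds, with a definable set of rank 1, as soon as some infinite definable set contains no non-algebraic type foreign to $p_0$. The argument is local, so it applies to any unidimensional definable set (Theorem \ref{local}). It also shows that non-orthogonality of all non-algebraic types to a single complete type of $SU$-rank 1 is enough for supersimplicity (Theorem \ref{onetype}). No groups and no Baire category are used, so we obtain in addition a new proof of Hrushovski's theorem.

The idea is as follows. If there is no weakly minimal formula, then every infinite definable set has an element from which a piece of rank 1 can be split off, leaving a non-algebraic remainder. We split each piece infinitely often, keeping the formulas and allowing the types to change. The limit is a linearly ordered configuration, so dense that adjoining an element of rank 1 cannot make any of its steps algebraic. This contradicts the local character of forking. Dense forking chains were studied for stable theories in [HLPTW]; what matters here is that the steps are measured by algebraic closure, so that they survive unions of chains of parameter sets. The construction needs a local form of elimination of $\exists^\infty$, modelled on Shami's theorem that unidimensional simple theories eliminate this quantifier [S3]. Two other tools, Lemma \ref{saturated} and Proposition \ref{transfer}, are variants of known results of Shami and Wagner on almost internality and finite analyzability (see [W, Proposition 3.4.9] and [S1, Section 2]). We prove all three in the form required.

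The general reference for simple theories is [W]. Throughout, $T$ is a complete simple theory in a possibly many-sorted language $L$, and $\CC$ is its monster model. The letters $A,B,C,E$ denote small sets, $K,M,N$ denote small models, and $a,b,c,\dots$ denote finite tuples. Definable sets may have parameters. We write $a\ind_B C$ for forking independence and $a\equiv_B a'$ for $tp(a/B)=tp(a'/B)$.

\section{The dichotomy}

We begin by fixing terminology.

\begin{definition}\em
1) A \emph{type in} a definable set $X$ is a type $tp(a/B)$ with $a\in X$ and $X$ defined over $B$. The supremum of the $SU$-ranks of these types is denoted by $SU(X)$. By taking non-forking extensions, it can be computed over any one set over which $X$ is defined. We call $X$ \emph{weakly minimal} if $SU(X)=1$.

\noindent 2) Let $Q$ be an $A$-invariant set of finite tuples and let $B\supseteq A$. The type $tp(a/B)$ is \emph{foreign to} $Q$ if $a\ind_C c$ whenever $C\supseteq B$, $a\ind_B C$ and $c\in Q$. It is \emph{almost $Q$-internal} if $a\in acl(Cc_1\dots c_k)$ for some $C\supseteq B$ with $a\ind_B C$ and some $c_1,\dots,c_k\in Q$. A definable set is almost $Q$-internal if all types in it over supersets of $A$ are.

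\noindent 3) Types $p\in S(A)$ and $q\in S(B)$ are \emph{non-orthogonal} if there are $C\supseteq AB$, $a\models p$ and $b\models q$ with $a\ind_A C$, $b\ind_B C$ and $a\nind_C b$.
\end{definition}

In the following theorem $P$ may be, for instance, the solution set of a partial type of $SU$-rank 1.

\begin{theorem}\label{dichotomy}
Let $T$ be any simple theory. Let $P$ be an $A$-invariant set such that $SU(c/A)\leq 1$ for all $c\in P$. Then either there is a weakly minimal definable set that is almost $P$-internal, or in every infinite definable set there is a non-algebraic type, over a superset of $A$, that is foreign to $P$.
\end{theorem}

Besides the usual forking calculus and the Lascar inequalities, we use the following standard results [K], [KP], [HKP].

\begin{fact}\label{basic}
1) There is no increasing chain $(C_i\mid i<|T|^+)$ with $a\nind_{C_i}C_{i+1}$ for all $i$.

\noindent 2) If $(e_i\mid i<\omega)$ is a Morley sequence over $B$ and is $Ba$-indiscernible, then $a\ind_B e_0$.

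\noindent 3) If $B\ind_A C$, $b\ind_A B$, $c\ind_A C$ and $Lstp(b/A)=Lstp(c/A)$, then there is $d\ind_A BC$ with $d\equiv_{AB}b$ and $d\equiv_{AC}c$. The tuples here may be infinite, and if $A$ is a model then $b\equiv_A c$ suffices.

\noindent 4) Every Lascar strong type over $A$ is type-definable over any model containing $A$.

\noindent 5) If $I$ is an infinite Morley sequence of $tp(e/K)$ and $e\ind_K I$, then $e\ind_I K$. (This holds because $Cb(e/K)\in dcl(I)$.)
\end{fact}

By \emph{exchange} we mean the following consequence of symmetry: if $SU(c/B)\leq 1$ and $d\in acl(Bc)\setminus acl(B)$, then $c\in acl(Bd)\setminus acl(B)$. A formula $\chi(z;y)$ is \emph{algebraic in $z$} if $\models\forall y\exists^{\leq k}z\,\chi(z;y)$ for some $k<\omega$. Whenever $c\in acl(b)$, some such $\chi\in L$ holds of $(c;b)$.

The first part of the proof needs no assumption on the rank of $P$.

\begin{definition}\em
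Let $P$ be any $A$-invariant set of finite tuples.

\noindent 1) For $B\supseteq A$, a \emph{$P$-witness for $a$ over $B$} is a pair $(C,c)$ such that
$$C\supseteq B,\quad a\ind_B C,\quad c\in P,\quad SU(c/C)=1,\quad c\in acl(Ca).$$

\noindent 2) A definable set $X$ is \emph{1-analyzable in $P$} if, for every $B\supseteq A$ over which $X$ is defined, every $a\in X$ with $a\notin acl(B)$ has a $P$-witness over $B$.

\noindent 3) A definable set $Y$ is \emph{algebraic over $X$} if there is a small set $B_0$ such that each $d\in Y$ lies in $acl(B_0a)$ for some $a\in X$.
\end{definition}

The existence of a witness depends only on $tp(a/B)$, and it passes from a non-forking extension to the original type. Hence it is enough to check 2) for those $B$ that contain a prescribed small set. If $P$ is as in Theorem \ref{dichotomy}, then $a$ has a $P$-witness over $B$ exactly when $tp(a/B)$ is not foreign to $P$.

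\begin{lemma}\label{exhaust}
Let $X$ be 1-analyzable in $P$ and defined over $B\supseteq A$. Let $a\in X$ and let $\bar d$ be a small, possibly infinite, tuple. Suppose $\GG$ is a family of small supersets of $B$, with $B\in\GG$, such that:

(i) $\GG$ is closed under unions of small increasing chains;

(ii) if $C\in\GG$, $C'\supseteq C$ and $C'\ind_C\bar d$, then $C'\in\GG$;

(iii) if $C\in\GG$, $c\in P$ and $SU(c/C)=1$, then $Cc\in\GG$.

\noindent Then $a\in acl(C)$ for some $C\in\GG$.
\end{lemma}

\proof Suppose not, and let $C\in\GG$. Take a $P$-witness $(C',c)$ for $a$ over $C$. Moving it by an automorphism over $Ca$, we may assume $C'\ind_{Ca}\bar d$, and so $C'\ind_C\bar d$. By (ii) and (iii) we have $C'c\in\GG$, while $a\nind_C C'c$. Repeating this step $|T|^+$ times, and using (i) at limits, contradicts Fact \ref{basic}(1).\qed

\begin{lemma}\label{inherit}
If $X$ is 1-analyzable in $P$, then so is every definable set $Y$ that is algebraic over $X$.
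\end{lemma}

\proof Let $B$ contain $A$, the parameters of $X$ and $Y$, and the set $B_0$ of the definition. Suppose $d\in Y$ is not in $acl(B)$ and has no $P$-witness over $B$. Choose $a\in X$ with $d\in acl(Ba)$, and put $\GG=\{C\supseteq B\mid d\ind_B C\}$. With $\bar d=d$, conditions (i) and (ii) of Lemma \ref{exhaust} follow from finite character and transitivity. Condition (iii) holds too, since $d\nind_C c$ would make $(C,c)$ a $P$-witness for $d$ over $B$. So $a$, and with it $d$, is algebraic over some $C\in\GG$. As $d\ind_B C$, we get $d\in acl(B)$, a contradiction.\qed

The next proposition is the central step.

\begin{proposition}\label{core}
Let $X$ be infinite, 1-analyzable in $P$, and defined over $M\supseteq A$. Assume:
\begin{itemize}
\item[$(*)$] whenever $\phi(x,y)\in L(M)$ and $\phi(\CC,b)$ is infinite and algebraic over $X$, there is $\sigma(y)\in tp(b/M)$ such that $\phi(\CC,b')$ is infinite for all $b'\models\sigma$.
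\end{itemize}
Then some weakly minimal set is algebraic over $X$.
\end{proposition}

\proof Assume there is no such set. A \emph{configuration} consists of a sequence $v_1,\dots,v_n$ of disjoint finite tuples of variables and a formula $\Phi(v_1,\dots,v_n)\in L(M)$. Some of the tuples, including $v_n$, are \emph{marked}, and we require:
\begin{itemize}
\item[(a)] every solution $d_1,\dots,d_n$ of $\Phi$ has $d_n\in X$, and has $d_i\in acl(Md_{<i}d_n)$ whenever $v_i$ is marked;
\item[(b)] some solution is \emph{free}, meaning that $d_i\notin acl(Md_{<i})$ whenever $v_i$ is marked.
\end{itemize}
The formula $x\in X$, with its single marked tuple $x$, is a configuration.

\begin{subclaim}\label{refine}
Let $v_i$ be marked in a configuration $\Phi$. There are new tuples of variables $y,z$ and a formula $\chi(z;y,v_i)\in L$, algebraic in $z$, such that $\Phi\wedge\chi$ is a configuration on
$$v_1,\dots,v_{i-1},\,y,\,z,\,v_i,\dots,v_n,$$
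where $z$ is marked, $y$ is unmarked, and the old marks are kept.
\end{subclaim}

\proof Fix a free solution $d_1,\dots,d_n$. By descending induction we choose formulas $\Phi_j(v_1,\dots,v_j)\in tp(d_{\leq j}/M)$ for $i\leq j\leq n$, starting with $\Phi_n=\Phi$. We arrange that every solution of $\Phi_{j-1}$ extends to a solution of $\Phi_j$, and does so in infinitely many ways if $v_j$ is marked.

Suppose $\Phi_j$ has been chosen and $j>i$. If $v_j$ is unmarked, let $\Phi_{j-1}=\exists v_j\Phi_j$. If $v_j$ is marked, the set $\Phi_j(d_{<j},\CC)$ is infinite, because it contains $d_j$. It is algebraic over $X$ by (a), because solutions of $\Phi_j$ extend to solutions of $\Phi$. So $(*)$ supplies $\Phi_{j-1}$.

For the same reasons, $Y=\Phi_i(d_{<i},\CC)$ is infinite and algebraic over $X$. It is therefore not weakly minimal. Put $B=Md_{<i}$ and choose $e\in Y$ with $SU(e/B)\geq 2$. By Lemma \ref{inherit}, $e$ has a $P$-witness $(C,c)$ over $B$. Since $SU(c/C)=1$ and $SU(e/C)\geq 2$, we have
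$$c\notin acl(C)\quad\mbox{and}\quad e\notin acl(Cc).$$
Choose a finite tuple $b$ from $C$ and a formula $\chi(z;y,v_i)\in L$, algebraic in $z$, with $\models\chi(c;b,e)$.

Starting from $d_{<i},e$, choose $d'_{i+1},\dots,d'_n$ one after another so that $\Phi_{i+1},\dots,\Phi_n$ are satisfied. At a marked position $j$ there is an infinite definable set of choices, so we can take $d'_j$ outside $acl(Cce\,d'_{i+1}\dots d'_{j-1})$. Then $d_{<i},b,c,e,d'_{i+1},\dots,d'_n$ is a free solution of $\Phi\wedge\chi$, which gives (b). Condition (a) persists for the old marked tuples. It holds for $z$ because $\chi$ is algebraic in $z$ and (a) held for $v_i$.\qed

Start with the configuration $x\in X$ and proceed in $\omega$ rounds. In each round, apply Subclaim \ref{refine} once to each marked tuple that is present at the start of the round. The result is a countable linear order $V$ of tuples of variables, with last element $x$, and an increasing sequence of conjunctions.

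For a marked $v\in V$, the requirement that $v$ is not algebraic over $M$ and its predecessors is a partial type over $M$. Any finite part of these requirements and of the conjunctions is satisfied by a free solution of a sufficiently late configuration. By compactness there is a tuple $\bar d=(d_v\mid v\in V)$ that satisfies all the conjunctions and has
\begin{equation}\label{free}
d_v\notin acl(Md_{<v})\quad\mbox{for every marked }v.
\end{equation}
Moreover, if $v$ is marked and $F$ is a finite set of predecessors of $v$, then
\begin{equation}\label{dense}
\mbox{there is a marked $z$ with $F<z<v$ and $d_z\in acl(d_{<z}d_v)$.}
\end{equation}
Indeed, take a round at whose start $F\cup\{v\}$ is present, and let $z$ be the marked tuple inserted immediately before $v$ in that round.

Now let
$$\GG=\{C\supseteq M\mid d_v\notin acl(Cd_{<v})\mbox{ for every marked }v\}.$$
By (\ref{free}) we have $M\in\GG$. We check the conditions of Lemma \ref{exhaust}. Condition (i) is the finite character of algebraic closure. For (ii), note that $C'\ind_C\bar d$ gives $d_v\ind_{Cd_{<v}}C'$ for every $v$.

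For (iii), let $C\in\GG$ and $SU(c/C)=1$, and suppose $Cc\notin\GG$. Then $d_v\in acl(Cc\,d_F)$ for some marked $v$ and some finite set $F$ of predecessors of $v$. Take $z$ as in (\ref{dense}). Since $F<z$,
$$d_z\in acl(Cc\,d_{<z})\setminus acl(Cd_{<z}).$$
By exchange, $c\in acl(Cd_{<z}d_z)\subseteq acl(Cd_{<v})$. Hence $d_v\in acl(Cd_{<v})$, contrary to $C\in\GG$. This proves (iii).

Since $d_x\in X$, Lemma \ref{exhaust} yields $C\in\GG$ with $d_x\in acl(C)$. This is impossible, because $x$ is marked.\qed

It remains to obtain $(*)$ in the setting of Theorem \ref{dichotomy}. This takes four lemmas, the first of which is well known.

\begin{lemma}\label{wm}
Let $Y$ be an infinite set defined over $B_0$, with no weakly minimal definable subset. Then $SU(a/B_0)=\infty$ for some $a\in Y$.
\end{lemma}

\proof Put $Y_0=Y$. Suppose $Y_n\subseteq Y$ is infinite and defined over $B_n$. Some type in $Y_n$ over $B_n$ has rank at least 2, so it has a non-algebraic forking extension over some $B_{n+1}\supseteq B_n$. A suitable formula in this extension forks over $B_n$ and defines an infinite set $Y_{n+1}\subseteq Y_n$. Any $a\in\bigcap_n Y_n$ satisfies $a\nind_{B_n}B_{n+1}$ for all $n$.\qed

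\begin{lemma}\label{saturated}
Let $Q$ be $M$-invariant, let $N\supseteq M$ be $|M|^+$-saturated, and let $a\ind_M N$. If $tp(a/M)$ is not foreign to $Q$, then $a\nind_N\bar c$ for some finite sequence $\bar c$ of elements of $Q$.
\end{lemma}

\proof There are a model $K\supseteq M$ and $c\in Q$ with $a\ind_M K$ and $a\nind_K c$: enlarge the set given by non-foreignness to a model that is independent from $ac$ over that set. Let $(a_ic_i\mid i<\omega)$ be a Morley sequence of $tp(ac/K)$, and put $I=(a_i\mid i<\omega)$ and $J=(c_i\mid i<\omega)$. Then $I\ind_M K$.

Regard $K$ as a tuple. Choose $I'$ inside $N$, and $K'$, with $K'I'\equiv_M KI$. Since $a\ind_M I'$, Fact \ref{basic}(3) gives $K^*$ such that
$$K^*\equiv_{Ma}K,\qquad K^*\equiv_{MI'}K',\qquad K^*\ind_M aI'.$$
In particular $a\ind_{K^*}I'$. Choose $c^*$ with $K^*ac^*\equiv_M Kac$ and $c^*\ind_{K^*a}I'$. Then choose $J'$ with $K^*I'J'\equiv_M KIJ$ and $J'\ind_{K^*I'}ac^*$. Now $I'J'$, read as a sequence of pairs, is a Morley sequence of $tp(ac^*/K^*)$, and $ac^*\ind_{K^*}I'J'$. By Fact \ref{basic}(5), $ac^*\ind_{I'J'}K^*$, and so
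$$a\ind_{MI'J'c^*}K^*.$$
If $a\ind_N J'c^*$, then $a\ind_M I'J'c^*$, and transitivity gives $a\ind_M K^*c^*$. This contradicts $a\nind_{K^*}c^*$. Thus $a\nind_N J'c^*$, and finite character completes the proof.\qed

\begin{definition}\em
We call a type $p\in S(A)$ of $SU$-rank 1 \emph{non-trivial} if there are $e,e'\models p$ and $E\supseteq A$ such that
$$e\ind_A e',\qquad Lstp(e/A)=Lstp(e'/A),\qquad e\in acl(Ee')\setminus acl(E).$$
\end{definition}

\begin{lemma}\label{nontrivial}
Let $P$ be as in Theorem \ref{dichotomy}. Let $Y$ be 1-analyzable in $P$ and defined over $B_0\supseteq A$, and let $a\in Y$ satisfy $SU(a/B_0)\geq\omega$. Then there are $C\supseteq B_0$ and $c\in P$ such that $c\in acl(Ca)\setminus acl(C)$ and $tp(c/A)$ is non-trivial.
\end{lemma}

\proof Let $B$ be obtained from $B_0$ by adding all members of $P$ that are algebraic over $B_0a$. Finite tuples from $B$ have finite rank over $B_0$, so $a\notin acl(B)$. Take a $P$-witness $(C,c)$ for $a$ over $B$. Then $SU(c/A)=1$. Also $c\notin acl(Ba)$, since $acl(Ba)=acl(B_0a)$ and $c$ is not contained in $B$. Choose a finite tuple $b$ from $C$ with $c\in acl(Bba)$. Note that $b\ind_B a$ and $c\notin acl(Bb)$.

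Let $(b_nc_n\mid n<\omega)$ be a Morley sequence of $tp(bc/Ba)$, and put $\bar b=(b_n\mid n<\omega)$. The $c_n$ have the same Lascar strong type over $A$. They are independent over $A$, because $c_n\notin acl(Bac_{<n})$. By transitivity,
\begin{equation}\label{bn}
b_n\ind_B a\,b_{<n}c_{<n}\quad\mbox{for all }n.
\end{equation}
Hence $a\ind_B\bar b$. As $c_n\in acl(Bb_na)\setminus acl(Bb_n)$, it follows that $c_n\notin acl(B\bar b)$ for all $n$.

Suppose that $c_n\notin acl(B\bar bc_{<n})$ for all $n$. Since $SU(c_n/A)=1$, this gives $c_n\ind_{Bb_n}b_{<n}c_{<n}$. Together with (\ref{bn}), this makes $(b_nc_n\mid n<\omega)$ a Morley sequence over $B$. By Fact \ref{basic}(2), $a\ind_B b_0c_0$, which contradicts $c_0\in acl(Bb_0a)\setminus acl(Bb_0)$.

So there are $i<n$ with $c_n\in acl(B\bar bc_{\leq i})\setminus acl(B\bar bc_{<i})$. Then $e=c_n$, $e'=c_i$ and $E=B\bar bc_{<i}$ show that $tp(c/A)$ is non-trivial.\qed

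The point of the next lemma is that $\theta$ is over $M$, although $Y$ need not be.

\begin{lemma}\label{cover}
Let $A\subseteq M\subseteq C$, let $Y$ be defined over $C$, and let $a\in Y$. Suppose $c\in acl(Ca)\setminus acl(C)$ and $tp(c/A)$ is non-trivial of $SU$-rank 1. Then there are a formula $\theta(z)\in L(M)$ satisfied by all realizations of $Lstp(c/A)$, a formula $\chi(z;x_1,\dots,x_n,w)\in L$ algebraic in $z$, and a tuple $m$, such that
$$\models\forall z\,\big(\theta(z)\rightarrow\exists x_1,\dots,x_n\in Y\ \chi(z;x_1,\dots,x_n,m)\big).$$
\end{lemma}

\proof Choose a model $K\supseteq C$ with $K\ind_C ac$, so that $c\in acl(Ka)\setminus acl(K)$ and $c\ind_A K$. Let $N\supseteq K$ be $|K|^+$-saturated, and let $Z$ be the set of realizations of $Lstp(c/A)$. We show that every $d\in Z$ is algebraic over $N$ together with finitely many elements of $Y$.

We may assume $d\notin acl(N)$, so $d\ind_A N$. Take $e,e',E$ as in the definition of non-triviality. After applying an automorphism over $A$, we may assume $e=d$, and then $e'\in Z$. By Fact \ref{basic}(3) there is $c'$ with
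$$c'\equiv_{Ad}e',\qquad c'\equiv_K c,\qquad c'\ind_A Kd.$$
Thus $dc'\ind_A K$. Choose $E'$ with $E'c'\equiv_{Ad}Ee'$ and $E'\ind_{Adc'}K$. Then $E'dc'\ind_A K$, so $d\ind_{E'}K$ and therefore $d\notin acl(KE')$. Since $SU(d/A)=1$, we get $d\ind_K E'$.

On the other hand, $d\in acl(E'c')$. As $c'\equiv_K c$, there is $a'\in Y$ with $c'\in acl(Ka')$. Hence $d\nind_{KE'}a'$, and $tp(d/K)$ is not foreign to $Y$. By Lemma \ref{saturated}, $d\nind_N\bar a$ for a finite sequence $\bar a$ from $Y$. This means $d\in acl(N\bar a)$, as claimed.

Consequently $Z$ is covered by the sets defined by $\exists\bar x\in Y^n\,\chi(z;\bar x,m)$, where $n<\omega$, $\chi\in L$ is algebraic in $z$, and $m$ is from $N$. These sets form a small family that is closed under finite unions. Since $Z$ is type-definable over $M$ by Fact \ref{basic}(4), compactness gives $\theta$, $\chi$ and $m$.\qed

\noindent\textbf{Proof of Theorem \ref{dichotomy}.} Assume the second alternative fails. Then some infinite definable set $X$ is 1-analyzable in $P$. Fix $M\supseteq A$ over which $X$ is defined. By Lemma \ref{inherit}, every definable set algebraic over $X$ is 1-analyzable in $P$. If such a set is weakly minimal, then it is almost $P$-internal: for a witness $(C,c)$ of a non-algebraic element $a$, exchange gives $a\in acl(Cc)$. So assume, towards a contradiction, that no weakly minimal set is algebraic over $X$.

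\begin{subclaim}\label{star}
Condition $(*)$ of Proposition \ref{core} holds.
\end{subclaim}

\proof Let $\phi(x,y)\in L(M)$, and let $Y=\phi(\CC,b)$ be infinite and algebraic over $X$. Definable subsets of $Y$ are also algebraic over $X$, so none of them is weakly minimal. By Lemma \ref{wm} there is $a\in Y$ with $SU(a/Mb)=\infty$. Apply Lemma \ref{nontrivial} with $B_0=Mb$ to get $C$ and $c$, and then Lemma \ref{cover} to get $\theta$, $\chi$ and $m$. The formula
$$\sigma(y)=\exists w\,\forall z\,\Big(\theta(z)\rightarrow\exists x_1\dots x_n\,\Big(\bigwedge_{j=1}^n\phi(x_j,y)\wedge\chi(z;x_1,\dots,x_n,w)\Big)\Big)$$
belongs to $tp(b/M)$. The set $\theta(\CC)$ is infinite, since it contains $c\notin acl(M)$. As $\chi$ is algebraic in $z$, the set $\phi(\CC,b')$ is infinite for every $b'\models\sigma$.\qed

Proposition \ref{core} now gives a weakly minimal set algebraic over $X$, which is the desired contradiction.\qed

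When $\exists^\infty$ is eliminated, the types of rank 1 need not be based on a common small set. The following was proved for countable hypersimple theories in [S5, Section 5].

\begin{corollary}
Let $T$ be any simple theory that eliminates $\exists^\infty$. Then either there is a weakly minimal definable set, or in every infinite definable set there is a non-algebraic type orthogonal to all types of $SU$-rank 1.
\end{corollary}

\proof Let $A=\emptyset$ and let $P$ be the set of all finite tuples. If the second alternative fails, some infinite definable set is 1-analyzable in $P$. Condition $(*)$ holds by elimination of $\exists^\infty$, so Proposition \ref{core} applies.\qed

\section{Supersimplicity}

To apply the dichotomy we must pass from one definable set of finite rank to another. We do this directly, without quotients, so elimination of hyperimaginaries is not needed.

\begin{proposition}\label{transfer}
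Let $X$ and $Q$ be defined over $M$, with $SU(Q)<\omega$. Suppose no non-algebraic type in $X$ over a superset of $M$ is foreign to $Q$. Then $SU(X)<\omega$.
\end{proposition}

\proof Let $x$ be the tuple of variables of $X$. Call $\phi(x,y)\in L(M)$ \emph{tame} if there is $n<\omega$ such that $SU(a/Mb)\leq n$ whenever $\models\phi(a,b)$. Formulas algebraic in $x$ are tame, and so are finite disjunctions of tame formulas. There are two further closure properties.
\begin{itemize}
\item[(a)] If $\phi(x,yz_1\dots z_k)$ is tame, then so is $\exists z_1,\dots,z_k\in Q\ \phi$. By the Lascar inequalities, the bound increases by at most $k\cdot SU(Q)$.
\item[(b)] If $\phi(x,y)$ is tame and $\psi(x,u)\in L$, then
$$\psi(x,u)\wedge\exists y\,\forall x'\,(\psi(x',u)\rightarrow\phi(x',y))$$
is tame. Indeed, if $(a,e)$ satisfies this formula, a value $b$ for $y$ can be chosen with $b\ind_{Me}a$. Then $\models\phi(a,b)$ and $SU(a/Me)=SU(a/Meb)\leq SU(a/Mb)$.
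\end{itemize}

Call a type in $X$ over $B\supseteq M$ \emph{large} if it contains no formula $\phi(x,b)$ with $\phi$ tame and $b$ from $B$. Large types are non-algebraic, and the union of a chain of large types is large. A large type $q$ has a large extension over any bigger set. Otherwise, by compactness, some $\psi(x,e)\in q$ would imply an instance of a tame formula, and (b) would show that $q$ is not large.

Suppose $SU(X)\geq\omega$. By compactness there is a large type over $M$. We show that every large $q\in S(B)$ has a large forking extension. Iterating this $|T|^+$ times then contradicts Fact \ref{basic}(1).

Take a model $K\supseteq B$, a $|K|^+$-saturated $N\supseteq K$, and a large extension $tp(a/N)$ of $q$. If this extension forks over $B$, we are done. If not, then $a\ind_K N$, and $tp(a/K)$ is not foreign to $Q$. Lemma \ref{saturated} gives a finite sequence $\bar c$ from $Q$ with $a\nind_N\bar c$. So $tp(a/N\bar c)$ is a forking extension of $q$, and it is large by (a).\qed

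\begin{theorem}\label{onetype}
Let $X$ be a definable set in a simple theory, and let $p\in S(A)$ have $SU$-rank 1. If every non-algebraic type in $X$ is non-orthogonal to $p$, then every type in $X$ has finite $SU$-rank.
\end{theorem}

\proof Let $P$ be the set of realizations of $p$. Then $X$ is 1-analyzable in $P$. Suppose some type in $X$ does not have finite rank. Passing to a non-forking extension, we may assume it is a type over a model $M\supseteq A$. By Lemma \ref{nontrivial}, $p$ is non-trivial.

By Theorem \ref{dichotomy} there is a weakly minimal set $D$ that is almost $P$-internal. Let $D$ be defined over $B\supseteq M$, and take $d\in D$ outside $acl(B)$. There are $C_0\supseteq B$ and $c_1,\dots,c_k\in P$ with $d\in acl(C_0c_1\dots c_k)\setminus acl(C_0)$. Let $j$ be least with $d\in acl(C_0c_{\leq j})$, and put $C=C_0c_{<j}$ and $c=c_j$. By exchange, $c\in acl(Cd)\setminus acl(C)$.

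Apply Lemma \ref{cover} with $Y=D$. The resulting set $\theta(\CC)$ contains all realizations of $Lstp(c/A)$. It has $SU$-rank at most $n$, since each of its elements is algebraic over $m$ and $n$ elements of $D$. Each of the boundedly many Lascar strong types extending $p$ is therefore contained in an $A$-conjugate of $\theta(\CC)$. By compactness, $P$ is contained in a finite union $Q$ of such conjugates, and $SU(Q)\leq n$.

A type that is not foreign to $P$ is not foreign to $Q$. Proposition \ref{transfer}, applied over a model containing $M$ and the parameters of $Q$, gives $SU(X)<\omega$. This is a contradiction.\qed

Call a definable or type-definable set \emph{unidimensional} if any two non-algebraic types in it are non-orthogonal.

\begin{theorem}\label{local}
If $X$ is a unidimensional definable set in a simple theory, then $SU(X)<\omega$.
\end{theorem}

\proof We may assume $X$ is infinite. There is a type of $SU$-rank 1 in $X$. Otherwise every non-algebraic type in $X$ would have a non-algebraic forking extension, and since unions of chains of non-algebraic types are non-algebraic, this would contradict Fact \ref{basic}(1).

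By Theorem \ref{onetype}, every type in $X$ has finite rank. By Lemma \ref{wm}, $X$ has a weakly minimal definable subset $D$. Let $X$ and $D$ be defined over $M$. Every non-algebraic type in $X$ over a superset of $M$ is non-orthogonal to a non-algebraic type in $D$, and so it is not foreign to $D$. Now apply Proposition \ref{transfer}.\qed

Two standard stable structures show that these theorems are sharp in the following sense. One type cannot be replaced by two in Theorem \ref{onetype}, and Theorem \ref{local} fails for type-definable sets.

\begin{example}\em
1) Let $V,W$ be infinite vector spaces over $\mathbb{F}_2$, with linear maps $f_n:W\to V$ such that $(f_0,\dots,f_n)$ maps $W$ onto $V^{n+1}$ for each $n<\omega$. The theory is stable and eliminates quantifiers. In the monster model, both $V$ and $U=\bigcap_n\ker f_n$ have $SU$-rank 1. Let $a\in W\setminus M$. If some $f_n(a)$ is not in $M$, then $tp(a/M)$ is non-orthogonal to the generic type of $V$. Otherwise $a-a'\in U$ for an independent realization $a'$ of $tp(a/M)$, so $tp(a/M)$ is non-orthogonal to the generic type of $U$. Yet $SU(a)=\infty$ when the $f_n(a)$ are independent and generic.

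\noindent 2) Let $F$ be a monster separably closed field of characteristic 2 with $[F:F^2]=2$, and name an element $t\notin F^2$. Write $x=\lambda_0(x)^2+t\lambda_1(x)^2$, and put $f_n=\lambda_1\circ\lambda_0^n$. The $f_n$ are additive and jointly surjective. Their common kernel is $k=\bigcap_n F^{2^n}$, which has a unique non-algebraic type over any set, of rank 1 (see [D]). Let $H=\{x\mid f_n(x)\in k\mbox{ for all }n\}$. The argument in 1), with $k$ in place of both $V$ and $U$, shows that every non-algebraic type in $H$ is non-orthogonal to the generic type of $k$. By stability, $H$ is unidimensional. As in 1), $H$ contains an element of $SU$-rank $\infty$.
\end{example}

We finish with the result on unidimensional theories.

\begin{corollary}\label{main}
Every unidimensional simple theory is supersimple, with a finite bound on the $SU$-rank in each sort. It is enough to assume that any two non-algebraic 1-types of the same sort are non-orthogonal.
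\end{corollary}

\proof Apply Theorem \ref{local} to each sort. By the Lascar inequalities, every finite tuple then has finite $SU$-rank.\qed

Supersimple theories eliminate hyperimaginaries [BPW]. So the hypothesis of hypersimplicity in [P], [S1], [S2] and [S5] holds automatically for unidimensional theories.

\begin{corollary}
Every unidimensional simple theory eliminates hyperimaginaries.
\end{corollary}

\end{document}
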